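\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ball}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Cantor sets of positive measure have no bases of exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42C15, 42C30}
\keywords{Spectrality, Riesz bases, nowhere dense sets, Beurling density}

\begin{abstract}
We show that a bounded closed or open set in $\RR^d$ whose boundary has positive Lebesgue measure admits no Riesz basis of exponentials. In particular, no compact nowhere dense set has one. This answers, for closed sets and in every dimension, Matolcsi's question whether a nowhere dense set can be spectral. The proof gives a strict form of Landau's density theorem: the frequencies of a Riesz sequence with lower bound $A$ on a compact nowhere dense set $K$ have upper density at most $|K|-A$. By taking the Fourier transform of a tiling equation, we also show that the product of such a set with an arbitrary measure, singular or not, is never spectral. We end with some open questions.
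\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Omega\subset\RR^d$ is a bounded measurable set of Lebesgue measure $|\Omega|>0$, and $\mathcal L_\Omega$ is Lebesgue measure restricted to $\Omega$. We write $e_\lambda(x)=e^{2\pi i\lambda\cdot x}$ and $E(\Lambda)=\{e_\lambda:\lambda\in\Lambda\}$. A finite measure $\mu$ is {\bf spectral} if some $E(\Lambda)$ is an orthogonal basis of $L^2(\mu)$, and $\Omega$ is a {\bf spectral set} if $\mathcal L_\Omega$ is spectral. Fuglede \cite{Fug} conjectured that the spectral sets are exactly the translational tiles. This is true for convex bodies \cite{LM} and false in general \cite{Tao,Mat}, with recent counterexamples already in the plane \cite{Zha}.

A bounded nowhere dense set cannot tile, since finitely many of its translates never cover a ball. In 2005 Matolcsi \cite{Mat} asked whether such a set can be spectral; see also \cite[\S1.6]{KLM}. On the line the answer is negative, by the periodicity theorem of Iosevich and Kolountzakis \cite{IK}. In higher dimensions, Kolountzakis, Lev and Matolcsi \cite[Theorem 1.9]{KLM} excluded the products of a symmetric Cantor set in $\RR$ with a bounded set. In a related direction, Lev and Matolcsi \cite[Theorem 3.6]{LM} proved that an open spectral set has a boundary of measure zero.

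The question makes sense for a much wider class of bases. We call $E(\Lambda)$ a {\bf Riesz sequence} on $\Omega$, with bounds $0<A\le B$, if
\begin{equation}\label{eq:riesz}
A\sum|c_\lambda|^2\le\int_\Omega\Big|\sum c_\lambda e_\lambda\Big|^2\le B\sum|c_\lambda|^2
\end{equation}
for all finitely supported $(c_\lambda)$. We call it a {\bf frame} on $\Omega$ if
\begin{equation}\label{eq:frame}
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\ft f(\lambda)|^2\le B\|f\|^2,\qquad f\in L^2(\Omega).
\end{equation}
A {\bf Riesz basis} is a complete Riesz sequence, and it is then a frame with the same bounds. An orthogonal basis has $A=B=|\Omega|$. By Landau's theorem \cite{Lan}, the Beurling densities satisfy $D^+(\Lambda)\le|\Omega|$ for a Riesz sequence and $D^-(\Lambda)\ge|\Omega|$ for a frame.

Riesz bases of exponentials exist on finite unions of intervals \cite{KN} and on all bounded lattice multi-tiles \cite{GL,Kol}, whose boundaries may be very wild. The first set without one was constructed by Kozma, Nitzan and Olevskii \cite{KNO}. Ortega-Cerd\`a \cite{OC} has recently shown that balls and triangles have none. A Cantor set of positive measure on the line has frames, and it has Riesz sequences of positive density \cite{BT}. To our knowledge it was not known, even on the line, whether it can have a Riesz basis. Our main result is that it cannot.

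\begin{theorem}\label{thm:main}
\begin{enumerate}
\item If $\Omega\subset\RR^d$ is closed or open and $|\partial\Omega|>0$, then $L^2(\Omega)$ has no Riesz basis of exponentials.
\item If $K\subset\RR^d$ is compact and nowhere dense, and $E(\Lambda)$ is a Riesz sequence on $K$ with lower bound $A$, then
$$D^+(\Lambda)\le|K|-A.$$
\end{enumerate}
\end{theorem}

The first part covers every compact nowhere dense set of positive measure, with no assumption of symmetry or product structure. It also covers the complement of such a set in a larger open cube, and every planar domain bounded by a Jordan curve of positive area. The second part shows that on these Cantor sets the critical density is never reached. A Riesz sequence of density $(1-\eps)|K|$ must have $A\le\eps|K|$.

For orthogonal bases we can allow an arbitrary second factor. Products with a singular factor were studied recently in \cite{KLLL}.

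\begin{theorem}\label{thm:product}
Let $\Omega\subset\RR^d$ be closed or open with $|\partial\Omega|>0$, and let $\nu$ be any Borel probability measure on $\RR^m$. Then $\mathcal L_\Omega\times\nu$ is not spectral.
\end{theorem}

A Riesz sequence on $\Omega$ is a Riesz sequence on $\overline\Omega$ with the same lower bound. So Theorem \ref{thm:main}(2) and Landau's theorem give the following.

\begin{corollary}\label{cor}
If a nowhere dense set $\Omega$ has a Riesz basis of exponentials with lower bound $A$, then $|\overline\Omega|\ge|\Omega|+A$. In particular, a nowhere dense set with $|\overline\Omega|<2|\Omega|$ is not spectral.
\end{corollary}

Matolcsi's question, as posed, does not require the set to be closed. We do not settle it for non-closed sets in dimension $d\ge2$ whose closure has at least twice their measure.

\subsection{Idea of the proof and the two boundary layers.}
For Theorem \ref{thm:product} we borrow one step from the method used by Kolountzakis and Lai \cite{KL} for measures on curves. A spectrum $\Lambda$ of a probability measure $\mu$ satisfies the tiling equation $|\ft\mu|^2*\delta_\Lambda=1$. They take its Fourier transform to see that $\ft{\delta_\Lambda}$ vanishes, away from the origin, on the differences between suitable pieces of the support. They then contradict this by a density estimate, which holds because the support is a null set.

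Our sets have positive measure, and the role of the null set is played by a thin layer around them. Suppose that $\Omega$ is compact and nowhere dense. Every small piece of $\Omega$ misses some translate $\Omega+t$ with $t$ tiny, and $\Lambda$ is a spectrum of that translate too. Since $\ft{\delta_\Lambda}$ does not connect different pieces of $\Omega$, it must carry the missing piece into $(\Omega+t)\setminus\Omega$. The translation depends on the piece, but all these target sets lie in one outer layer of arbitrarily small measure. There is not enough room in it for all the pieces.

This argument proves Theorem \ref{thm:product}. For a Riesz sequence there is no exact tiling equation, and we make the same count with traces of Gram matrices. This gives two density theorems for a system that works on several sets at once. In both, $\Omega_1,\dots,\Omega_k\subset\RR^d$ are bounded sets of positive measure, and
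$$U=\Omega_1\cup\dots\cup\Omega_k,\qquad I=\Omega_1\cap\dots\cap\Omega_k.$$

\begin{theorem}\label{thm:upper}
Suppose that $E(\Lambda)$ is a Riesz sequence with lower bound $A$ on each $\Omega_j$, and let $D=D^+(\Lambda)$. Then
$$D\le|U|-\frac{A}{A+D}\,|U\setminus I|.$$
\end{theorem}

\begin{theorem}\label{thm:lower}
Suppose that $E(\Lambda)$ is a frame with lower bound $A$ on each $\Omega_j$, and that the upper inequality in \eqref{eq:frame} holds on $U$ with constant $B$. Then
$$D^-(\Lambda)\ge|I|+\frac AB\,|U\setminus I|.$$
\end{theorem}

For $k=1$ these are Landau's two inequalities. Our proofs use his concentration operators, and the integration over large balls follows Nitzan and Olevskii \cite{NO}. The trace of a shifted inverse, which produces the gain in Theorem \ref{thm:upper}, is modelled on the barrier function of Batson, Spielman and Srivastava \cite{BSS}. For earlier comparisons of a basis on a set with the same basis on its translates, see \cite{KNO,LM}.

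Section \ref{s:prelim} collects the tools, and Section \ref{s:density} proves Theorems \ref{thm:upper} and \ref{thm:lower}. Theorem \ref{thm:main} is deduced in Section \ref{s:riesz}, together with a necessary condition valid for all bounded sets. Theorem \ref{thm:product} is proved in Section \ref{s:product}, and Section \ref{s:open} lists some open questions.

\section{Preliminaries}\label{s:prelim}

We use the Fourier transform $\ft f(\xi)=\int f(x)e^{-2\pi i\xi\cdot x}dx$ and write $\delta_\Lambda=\sum_{\lambda\in\Lambda}\delta_\lambda$.

\subsection{Densities.}
The letter $\ball$ denotes a ball $B(x,r)$. All terms $o(r^d)$ are taken as $r\to\infty$ and are uniform in the center $x$. The {\bf Beurling densities} are
$$D^+(\Lambda)=\limsup_{r\to\infty}\sup_x\frac{\#(\Lambda\cap\ball)}{|\ball|},\qquad
D^-(\Lambda)=\liminf_{r\to\infty}\inf_x\frac{\#(\Lambda\cap\ball)}{|\ball|}.$$
A positive measure $\sigma$ is {\bf translation-bounded} if $\sup_x\sigma(B(x,1))<\infty$.

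The lower inequality in \eqref{eq:riesz}, applied to $e_\lambda-e_{\lambda'}$, shows that $\Lambda$ is separated. By the Plancherel--P\'olya inequality, a separated set satisfies the upper inequalities in \eqref{eq:riesz} and \eqref{eq:frame} on every bounded set. The upper inequality in \eqref{eq:frame}, applied to $f=\one_\Omega e_\xi$, shows that $|\ft{\one_\Omega}|^2*\delta_\Lambda$ is bounded. Thus $\delta_\Lambda$ is translation-bounded both for Riesz sequences and for frames. The bounds in \eqref{eq:riesz} and \eqref{eq:frame} do not change when $\Omega$ is translated.

\begin{lemma}\label{lm:tails}
If $\sigma$ is translation-bounded and $0\le g\in L^1(\RR^d)$, then
$$\int_{\ball^c}g*(\one_\ball\,\sigma)+\int_{\ball}g*(\one_{\ball^c}\,\sigma)=o(r^d).$$
\end{lemma}

\begin{proof}
The left side equals $\int g(\eta)\,\sigma\big(\ball\triangle(\ball-\eta)\big)\,d\eta$. For $r\ge1$ we have
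$$\sigma\big(\ball\triangle(\ball-\eta)\big)\le C\min\{r^d,\,(1+|\eta|)r^{d-1}\},$$
with $C$ independent of the center. Divide by $r^d$ and use dominated convergence.
\end{proof}

\subsection{Boundary layers.}
For $\eps>0$ put
$$U_\eps=\{x:|B(x,\eps)\cap\Omega|>0\},\qquad I_\eps=\{x:|B(x,\eps)\setminus\Omega|=0\}.$$
Up to null sets, $I_\eps\subset\Omega\subset U_\eps$. The {\bf outer} and {\bf inner layers} of $\Omega$ are
$$L^+_\eps=U_\eps\setminus\Omega,\qquad L^-_\eps=\Omega\setminus I_\eps.$$

\begin{lemma}\label{lm:layers}
\begin{enumerate}
\item Let $t_1=0,t_2,\dots$ be a dense sequence in $B(0,\eps)$. Up to null sets, $\bigcup_j(\Omega+t_j)=U_\eps$ and $\bigcap_j(\Omega+t_j)=I_\eps$.
\item If $\Omega$ is closed, then $\partial\Omega\subset L_\eps^-$ for all $\eps$, and $|L^+_\eps|\to0$ as $\eps\to0$.
\item If $\Omega$ is open, then $\partial\Omega\subset L_\eps^+$ for all $\eps$, and $|L^-_\eps|\to0$ as $\eps\to0$.
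\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a bounded measurable set $Y$, Fubini's theorem gives
$$\int_{B(0,\eps)}|Y\cap(\Omega+t)|\,dt=\int_Y|B(y,\eps)\cap\Omega|\,dy.$$
The integrand on the left is continuous in $t$. Hence $Y$ is essentially disjoint from all the $\Omega+t_j$ if and only if it is essentially disjoint from $U_\eps$. This proves the first identity. The same argument for $\Omega^c$ proves the second.

(2) A ball centered at a point of $\partial\Omega$ meets the open set $\Omega^c$, so it meets it in positive measure. Also, $U_\eps$ lies in the $\eps$-neighborhoods of $\Omega$, which decrease to $\Omega$.

(3) A ball centered at a point of $\partial\Omega$ meets $\Omega$ in positive measure. Also, the sets $I_\eps$ increase as $\eps$ decreases, and they eventually contain each point of $\Omega$.
\end{proof}

\subsection{The Fourier transform of a tiling equation.}
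We will use the following result; see \cite[Theorem 2.2]{KLM} and \cite[Theorem 4.1]{KLev}.

\begin{lemma}\label{lm:support}
Let $g\in L^1(\RR^d)$ with $\int g=1$, and let $\sigma$ be translation-bounded. If $g*\sigma=w$ a.e.\ for a constant $w>0$, then $\ft\sigma=w\,\delta_0$ in the open set $\{\ft g\ne0\}$.
\end{lemma}

\section{Proofs of Theorems \ref{thm:upper} and \ref{thm:lower}}\label{s:density}

In this section $\delta_\Lambda$ is translation-bounded, $\Lambda_\ball=\Lambda\cap\ball$ and $n=\#\Lambda_\ball$.

\subsection{Riesz sequences.}
For a bounded measurable set $E$, let $Q(E)$ be the positive semidefinite $n\times n$ matrix defined by
$$\langle Q(E)c,c\rangle=\int_E\Big|\sum_{\lambda\in\Lambda_\ball}c_\lambda e_\lambda\Big|^2.$$
It is additive in $E$, and $\tr Q(E)=n|E|$. In matrix inequalities we identify a scalar with the corresponding multiple of the identity.

\begin{lemma}\label{lm:trace}
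Fix $E$ and $\kappa>0$. If $R$ is a Hermitian matrix with $R\ge\kappa$ and $R\ge Q(E)$, then
$$\tr\big(R^{-1}Q(E)\big)\le|E|\,|\ball|+o(r^d),$$
where the error does not depend on $R$.
\end{lemma}

\begin{proof}
Write $p_c=\sum_{\lambda\in\Lambda_\ball}c_\lambda e_\lambda$. For $\zeta\in\RR^d$ define $v_\zeta\in\CC^n$ by $\langle c,v_\zeta\rangle=\ft{\one_Ep_c}(\zeta)$. Plancherel's theorem gives $Q(E)=\int v_\zeta v_\zeta^*\,d\zeta$, so
\begin{equation}\label{eq:trace}
\tr\big(R^{-1}Q(E)\big)=\int\langle R^{-1}v_\zeta,v_\zeta\rangle\,d\zeta.
\end{equation}
By the Cauchy--Schwarz inequality,
$$|\langle c,v_\zeta\rangle|^2\le|E|\,\langle Q(E)c,c\rangle\le|E|\,\langle Rc,c\rangle.$$
Taking $c=R^{-1}v_\zeta$ shows that the integrand in \eqref{eq:trace} is at most $|E|$. We use this bound on $\ball$. The integrand is also at most
$$\kappa^{-1}\|v_\zeta\|^2=\kappa^{-1}\big(|\ft{\one_E}|^2*\delta_{\Lambda_\ball}\big)(\zeta),$$
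and the integral of this over $\ball^c$ is $o(r^d)$ by Lemma \ref{lm:tails}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $V=U\setminus I$. Each point of $V$ lies outside some $\Omega_j$. So there is a measurable partition $V=E_1\cup\dots\cup E_k$ with $E_j\cap\Omega_j=\varnothing$.

Put $Q=Q(U)$ and fix $0<a<A$. Since $E_j$ and $\Omega_j$ are disjoint subsets of $U$,
$$Q\ge Q(E_j)+Q(\Omega_j)\ge Q(E_j)+A.$$
Thus $R=Q-a$ satisfies the hypotheses of Lemma \ref{lm:trace} for every $E_j$, with $\kappa=A-a$. Summing over $j$, we get
\begin{equation}\label{eq:V}
\tr\big((Q-a)^{-1}Q(V)\big)\le|V|\,|\ball|+o(r^d).
\end{equation}
The same lemma with $R=Q$ and $E=I$ gives
\begin{equation}\label{eq:I}
\tr\big(Q^{-1}Q(I)\big)\le|I|\,|\ball|+o(r^d).
\end{equation}

For $q>a$ and $0\le\theta\le1$, the Cauchy--Schwarz inequality applied to $q=(q-a)+a$ yields
$$\frac1q\le\frac{\theta^2}{q-a}+\frac{(1-\theta)^2}{a}.$$
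Hence $Q^{-1}\le\theta^2(Q-a)^{-1}+(1-\theta)^2a^{-1}$. We take the trace against the positive matrix $Q(V)$. Using $Q=Q(I)+Q(V)$, \eqref{eq:V} and \eqref{eq:I}, we obtain
\begin{align*}
n&=\tr\big(Q^{-1}Q(I)\big)+\tr\big(Q^{-1}Q(V)\big)\\
&\le|I|\,|\ball|+\theta^2|V|\,|\ball|+\frac{(1-\theta)^2}{a}\,n|V|+o(r^d).
\end{align*}
Divide by $|\ball|$, and let $r\to\infty$ along balls with $n/|\ball|\to D$. With the choice $\theta=D/(D+a)$ this gives
$$D\le|I|+\Big(\theta^2+\frac{(1-\theta)^2D}{a}\Big)|V|=|I|+\frac{D}{D+a}\,|V|.$$
The theorem follows by letting $a\to A$, since $|I|+|V|=|U|$.
\end{proof}

\subsection{Frames.}
We first find many functions on a given set whose samples are concentrated in $\ball$.

\begin{lemma}\label{lm:subspace}
Assume the hypotheses of Theorem \ref{thm:lower}, and fix a measurable set $E\subset U$ and $\eta>0$. There is a finite-dimensional subspace $\mathcal V\subset L^2(E)$ with $\dim\mathcal V\ge|E|\,|\ball|-o(r^d)$ such that
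$$\sum_{\lambda\in\Lambda\setminus\ball}|\ft f(\lambda)|^2\le\eta\|f\|^2,\qquad f\in\mathcal V.$$
\end{lemma}

\begin{proof}
Define bounded positive operators $C$ and $S$ on $L^2(E)$ by
$$\langle Cf,f\rangle=\int_\ball|\ft f|^2,\qquad\langle Sf,f\rangle=\sum_{\lambda\in\Lambda\setminus\ball}|\ft f(\lambda)|^2.$$
Then $C\le1$, and $C$ has finite trace. Let $g=|\ft{\one_E}|^2$, so that $\int g=|E|$. By Lemma \ref{lm:tails}, applied to Lebesgue measure and to $\delta_\Lambda$,
$$\tr C^2=\int_\ball g*\one_\ball=|E|\,|\ball|-o(r^d),\qquad\tr(CS)=\int_\ball g*\delta_{\Lambda\setminus\ball}=o(r^d).$$
Let $X=C-\eta^{-1}S$, and let $\Pi$ be its spectral projection for $(0,\infty)$. Since $X\le1$, we have $X\le\Pi$. Therefore
$$\operatorname{rank}\Pi\ge\tr(C\Pi)\ge\tr(CX)=|E|\,|\ball|-o(r^d).$$
For $f$ in the range of $\Pi$ we have $\langle Sf,f\rangle\le\eta\langle Cf,f\rangle\le\eta\|f\|^2$. We take for $\mathcal V$ a subspace of this range of the required dimension.
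\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $E_0=I$, and partition $U\setminus I$ into measurable sets $E_1,\dots,E_k$ with $E_j\subset\Omega_j$. Fix $0<\eta<A/2$, and let $\mathcal V_j\subset L^2(E_j)$, $0\le j\le k$, be given by Lemma \ref{lm:subspace}. Define
$$T:L^2(U)\to\CC^n,\qquad Tf=(\ft f(\lambda))_{\lambda\in\Lambda_\ball},$$
so that $\|T\|^2\le B$.

Let $f\in\mathcal V_0$ and $h\in\mathcal V_j$ with $j\ge1$. Then $f\perp h$ and $f+h\in L^2(\Omega_j)$. The samples of $f+h$ outside $\ball$ have square sum at most $2\eta(\|f\|^2+\|h\|^2)$. So the lower frame bound on $\Omega_j$ gives
$$\|T(f+h)\|^2\ge(A-2\eta)\big(\|f\|^2+\|h\|^2\big).$$
In particular $T$ is injective on $\mathcal V_0$. The orthogonal projection $P$ onto $(T\mathcal V_0)^\perp$ thus has rank $n-\dim\mathcal V_0$, and
$$\|PTh\|^2=\min_{f\in\mathcal V_0}\|T(f+h)\|^2\ge(A-2\eta)\|h\|^2.$$
The spaces $\mathcal V_1,\dots,\mathcal V_k$ are mutually orthogonal. Summing over an orthonormal basis of each of them, we get
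$$(A-2\eta)\sum_{j=1}^k\dim\mathcal V_j\le\|PT\|_{HS}^2\le B\,(n-\dim\mathcal V_0).$$
Hence
$$n\ge\Big(|I|+\frac{A-2\eta}{B}\,|U\setminus I|\Big)|\ball|-o(r^d).$$
It remains to let $r\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Non-existence of Riesz bases}\label{s:riesz}

\subsection{The two layers are comparable.}
We apply the density theorems to small translates of one set. The outcome is a necessary condition that involves no topological assumption on $\Omega$.

\begin{proposition}\label{pr:layers}
Let $E(\Lambda)$ be a Riesz basis on $\Omega$ with lower bound $A$. Let $B'$ be a constant for which the upper inequality in \eqref{eq:frame} holds on $U_1$. Then, for $0<\eps\le1$,
\begin{equation}\label{eq:layers}
\frac{A}{|\Omega|}\,|L^-_\eps|\le|L^+_\eps|\le\frac{B'}{A}\,|L^-_\eps|.
\end{equation}
\end{proposition}

\begin{proof}
The case $k=1$ of Theorems \ref{thm:upper} and \ref{thm:lower} gives $D^+(\Lambda)=D^-(\Lambda)=|\Omega|$. Now apply both theorems to $\Omega_j=\Omega+t_j$, $1\le j\le k$, with $t_j$ as in Lemma \ref{lm:layers}(1), and let $k\to\infty$. Since $|U_\eps\setminus I_\eps|=|L_\eps^+|+|L_\eps^-|$, we obtain
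$$|L^+_\eps|\ge\frac{A}{A+|\Omega|}\big(|L_\eps^+|+|L_\eps^-|\big),\qquad
|L^-_\eps|\ge\frac{A}{B'}\big(|L_\eps^+|+|L_\eps^-|\big).$$
These imply \eqref{eq:layers}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) By Lemma \ref{lm:layers}(2) and (3), one of the two layers has measure at least $|\partial\Omega|>0$ for every $\eps$, while the measure of the other tends to $0$. This is incompatible with \eqref{eq:layers}.

(2) Take $\Omega=K$ and let $D=D^+(\Lambda)$. Every ball meets the open set $K^c$, so $I_\eps=\varnothing$. Theorem \ref{thm:upper} and Lemma \ref{lm:layers}(1) give
$$D\le\frac{D}{A+D}\,|U_\eps|.$$
Since $|U_\eps|\to|K|$ as $\eps\to0$, we get $A+D\le|K|$ when $D>0$. When $D=0$, the inequality $A\le|K|$ follows by testing \eqref{eq:riesz} on a single exponential.
\end{proof}

\subsection{Three examples.}
Proposition \ref{pr:layers} also applies to sets with a very small boundary.

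\begin{example}
The compact set
$$\Omega=[0,1]\setminus\bigcup_{j\ge2}\Big(\frac1j,\ \frac1j+\frac1{j^3}\Big)$$
has countable boundary and no Riesz basis of exponentials. Indeed, let $N=\lceil\eps^{-1/2}\rceil$. Every point of $[0,1/N]$ is at distance less than $\eps$ from one of the removed intervals. So for small $\eps$,
$$|L_\eps^-|\ge\frac1N-\sum_{j>N}j^{-3}\ge\frac1{2N}\gtrsim\eps^{1/2}.$$
On the other hand,
$$|L_\eps^+|\le2\eps+\sum_{j\ge2}\min\{2\eps,j^{-3}\}\lesssim\eps^{2/3}.$$
This violates the first inequality in \eqref{eq:layers}.
\end{example}

The next two examples show that the hypotheses of Theorem \ref{thm:main}(1) are needed.

\begin{example}
Let $K\subset(0,1)$ be compact, nowhere dense and of positive measure, and let
$$\Omega=K\cup\big(([0,1]\setminus K)+2\big).$$
This set is a fundamental domain of $\ZZ$, so $\ZZ$ is a spectrum for it and $A=|\Omega|=1$. Its boundary has measure $2|K|$, so we cannot drop the assumption that the set is closed or open. Both $|L_\eps^+|$ and $|L^-_\eps|$ tend to $|K|$. Hence the constant in the first inequality of \eqref{eq:layers} cannot be improved.
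\end{example}

\begin{example}
Partition $[0,1]$, up to a null set, into compact nowhere dense sets $K_1,K_2,\dots$. Then $\bigcup_j(K_j+2j)$ is closed, nowhere dense and of measure $1$, and $\ZZ$ is a spectrum for it. So boundedness is needed too.
\end{example}

\section{Non-spectrality of products}\label{s:product}

When $\nu$ is singular, the Beurling densities of a spectrum of $\mathcal L_\Omega\times\nu$ no longer reflect the measure of $\Omega$. We therefore return to the tiling equation. As in \cite{KL}, we sum over the projection of the spectrum to one factor, and we locate the support of the Fourier transform of the resulting measure.

By a dilation we may assume that $|\Omega|=1$. Let
$$\Delta=\{t:|\Omega\cap(\Omega+t)|>0\},$$
which is a symmetric open neighborhood of the origin. When $\nu$ is a point mass, the next lemma is essentially the weak tiling theorem of Lev and Matolcsi \cite{LM}.

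\begin{lemma}\label{lm:weak}
If $\mathcal L_\Omega\times\nu$ is spectral, then there is a positive, locally finite measure $\omega$ on $\RR^d$ such that $\omega=\delta_0$ in $\Delta$ and
$$\omega(t+\Omega)=\omega(t-\Omega)=1\quad\text{for a.e. }t.$$
\end{lemma}

\begin{proof}
Let $\{(\xi_j,\eta_j)\}$ be a spectrum, and put $H=L^2(\nu)$ and $u_j=e_{\eta_j}\in H$. The functions $e_{\xi_j}u_j$ form an orthonormal basis of $L^2(\Omega;H)$. For $a,b\in H$ define
$$\sigma_{a,b}=\sum_j\langle a,u_j\rangle\langle u_j,b\rangle\,\delta_{\xi_j}.$$
Parseval's identity for $e_\xi a$ is the tiling equation
$$|\ft{\one_\Omega}|^2*\sigma_{a,a}=\|a\|^2.$$
It shows that $\sigma_{a,a}$ is translation-bounded. The Fourier transform of $|\ft{\one_\Omega}|^2$ is the function $t\mapsto|\Omega\cap(\Omega+t)|$. So Lemma \ref{lm:support} and polarization give
\begin{equation}\label{eq:gap}
\ft{\sigma_{a,b}}=\langle a,b\rangle\,\delta_0\quad\text{in }\Delta.
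\end{equation}

Fix a unit vector $a\in H$. For small $\rho>0$ take a smooth function $\phi_\rho$ supported in $B(0,\rho)$ with $\|\phi_\rho\|_2=1$, and put $c_j=\ft{\phi_\rho}(\xi_j)\langle a,u_j\rangle$. The autocorrelation of $\phi_\rho$ is supported in $\Delta$, so \eqref{eq:gap} gives
$$\sum_j|c_j|^2=\int|\ft{\phi_\rho}|^2\,d\sigma_{a,a}=1.$$
The Fourier transforms of the indicators of the sets $t\pm\Omega$ all have the same zeros. Hence the functions $e_{\xi_j}u_j$ are orthonormal in each of the spaces $L^2(t\pm\Omega;H)$. Averaging over $t$ shows that the series
$$\Phi_\rho=\sum_jc_je_{\xi_j}u_j$$
converges in $L^2_{\rm loc}(\RR^d;H)$. The measure $\omega_\rho=\|\Phi_\rho(x)\|^2dx$ satisfies
\begin{equation}\label{eq:mass}
\omega_\rho(t\pm\Omega)=1\quad\text{for all }t.
\end{equation}

For $b\in H$, the function $\langle\Phi_\rho,b\rangle$ is the convolution of $\phi_\rho$ with the inverse Fourier transform of $\sigma_{a,b}$. By \eqref{eq:gap}, we have $\Phi_\rho=\phi_\rho a$ a.e.\ on any given compact subset of $\Delta$, once $\rho$ is small.

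By \eqref{eq:mass}, the measures $\omega_\rho$ are uniformly bounded on compact sets. Let $\omega$ be a vague limit of them along a sequence $\rho\to0$. Then $\omega=\delta_0$ in $\Delta$. Integrating \eqref{eq:mass} against a continuous compactly supported function of $t$ and passing to the limit, we get $\omega(t\pm\Omega)=1$ a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Suppose that the product is spectral, and let $\omega$ be given by Lemma \ref{lm:weak}. For bounded measurable sets $X,Y$ put
$$[X,Y]=\int|(X+s)\cap Y|\,d\omega(s)=\int_X\omega(Y-x)\,dx=\int_Y\omega(y-X)\,dy.$$
This is nonnegative and additive in each argument, and it has two further properties.
\begin{enumerate}
\item[(a)] $[X,\Omega+t]=[\Omega+t,X]=|X|$ for all $t$.
\item[(b)] $[X,Y]=0$ if $X$ and $Y$ are disjoint subsets of one translate of $\Omega$.
\end{enumerate}
Property (a) follows from $\omega(t\pm\Omega)=1$. For (b), note that $|(X+s)\cap Y|$ vanishes for $s=0$ and for $s\notin\Delta$.

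Let $0<\eps\le1$, and let $U$ and $I$ be the union and the intersection of the sets $\Omega_j=\Omega+t_j$, $1\le j\le k$, with $t_j$ as in Lemma \ref{lm:layers}(1). Partition $\Omega\setminus I$ into sets $E_j$ with $E_j\cap\Omega_j=\varnothing$. By (a) and (b),
$$|E_j|=[E_j,\Omega_j]=[E_j,\Omega_j\setminus\Omega]\le[E_j,U\setminus\Omega].$$
Summing over $j$, we get
$$|\Omega\setminus I|\le[\Omega,U\setminus\Omega]=|U\setminus\Omega|.$$
Next, partition $U\setminus\Omega$ into sets $G_j\subset\Omega_j$. In the same way,
$$|G_j|=[G_j,\Omega]=[G_j,\Omega\setminus\Omega_j]\le[G_j,\Omega\setminus I].$$
Summing again, we get
$$|U\setminus\Omega|\le[U,\Omega\setminus I]\le C\,|\Omega\setminus I|,\qquad C=\omega\big(B(0,\operatorname{diam}\Omega+2)\big).$$
Letting $k\to\infty$, we find that
$$|L_\eps^-|\le|L^+_\eps|\le C\,|L_\eps^-|\qquad(0<\eps\le1).$$
Since $|\partial\Omega|>0$, this contradicts Lemma \ref{lm:layers}(2) if $\Omega$ is closed, and Lemma \ref{lm:layers}(3) if $\Omega$ is open.
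\end{proof}

\section{Discussions and open questions}\label{s:open}

\subsection{Nowhere dense sets that are not closed.}
For a nowhere dense set the inner layer is the whole set, up to a null set, and the outer layer shrinks to a subset of $\overline\Omega\setminus\Omega$. Our count leads to a contradiction only when this last set is too small. What remains of Matolcsi's question is the following.

\begin{question}
Can a bounded nowhere dense set $\Omega\subset\RR^d$, $d\ge2$, with $|\overline\Omega|\ge2|\Omega|$ be spectral?
\end{question}

For Riesz bases we do not know, even when $d=1$, whether a bounded nowhere dense set that is not closed can have one.

\subsection{The best lower bound at a given density.}
Theorem \ref{thm:upper} cannot be improved for general families of sets. Take $U=[0,q]$ with an integer $q\ge2$, and obtain $\Omega_j$ by removing the $j$-th unit interval. Let $\Lambda=\ZZ+\{0,\frac1q,\dots,\frac{p-1}q\}$ with $1\le p<q$. Then $I$ is a null set, $D=p$ and $A=q-p$, so equality holds. The translates of a single Cantor set form a much richer family, and they may force a stronger inequality.

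\begin{question}
Given a compact nowhere dense set $K$ and $0<D<|K|$, what is the supremum of the lower bounds of Riesz sequences on $K$ with density $D$?
\end{question}

\subsection{Riesz bases with a singular factor.}
The proof of Theorem \ref{thm:main} counts frequencies in large balls, and the proof of Theorem \ref{thm:product} uses exact orthogonality. Neither covers the common generalization of the two.

\begin{question}
Let $K$ be a Cantor set of positive measure and let $\nu$ be a singular measure. Can $L^2(\mathcal L_K\times\nu)$ have a Riesz basis of exponentials?
\end{question}

\begin{thebibliography}{KLLL26}

\bibitem[BSS12]{BSS} J. Batson, D. Spielman and N. Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. 41 (2012).

\bibitem[BT87]{BT} J. Bourgain and L. Tzafriri, \emph{Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. 57 (1987).

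\bibitem[Fug74]{Fug} B. Fuglede, \emph{Commuting self-adjoint partial differential operators and a group theoretic problem}, J. Funct. Anal. 16 (1974).

\bibitem[GL14]{GL} S. Grepstad and N. Lev, \emph{Multi-tiling and Riesz bases}, Adv. Math. 252 (2014).

\bibitem[IK13]{IK} A. Iosevich and M. N. Kolountzakis, \emph{Periodicity of the spectrum in dimension one}, Anal. PDE 6 (2013).

\bibitem[Kol15]{Kol} M. N. Kolountzakis, \emph{Multiple lattice tiles and Riesz bases of exponentials}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem[KL25]{KL} M. N. Kolountzakis and C.-K. Lai, \emph{Non-spectrality of some piecewise smooth curves and unions of line segments}, arXiv:2507.00581.

\bibitem[KLLL26]{KLLL} M. N. Kolountzakis, C.-K. Lai, K. Lai and J. Li, \emph{Spectrality of factors of product spectral measures}, arXiv:2607.01500.

\bibitem[KL16]{KLev} M. N. Kolountzakis and N. Lev, \emph{On non-periodic tilings of the real line by a function}, Int. Math. Res. Not. (2016).

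\bibitem[KLM23]{KLM} M. N. Kolountzakis, N. Lev and M. Matolcsi, \emph{Spectral sets and weak tiling}, Sampl. Theory Signal Process. Data Anal. 21 (2023); arXiv:2209.04540.

\bibitem[KN15]{KN} G. Kozma and S. Nitzan, \emph{Combining Riesz bases}, Invent. Math. 199 (2015).

\bibitem[KNO23]{KNO} G. Kozma, S. Nitzan and A. Olevskii, \emph{A set with no Riesz basis of exponentials}, Rev. Mat. Iberoam. 39 (2023).

\bibitem[Lan67]{Lan} H. J. Landau, \emph{Necessary density conditions for sampling and interpolation of certain entire functions}, Acta Math. 117 (1967).

\bibitem[LM22]{LM} N. Lev and M. Matolcsi, \emph{The Fuglede conjecture for convex domains is true in all dimensions}, Acta Math. 228 (2022).

\bibitem[Mat05]{Mat} M. Matolcsi, \emph{Fuglede's conjecture fails in dimension 4}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem[NO12]{NO} S. Nitzan and A. Olevskii, \emph{Revisiting Landau's density theorems for Paley--Wiener spaces}, C. R. Math. Acad. Sci. Paris 350 (2012).

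\bibitem[OC26]{OC} J. Ortega-Cerd\`a, \emph{There are no Riesz bases of exponentials in balls and triangles}, arXiv:2609.18426.

\bibitem[Tao04]{Tao} T. Tao, \emph{Fuglede's conjecture is false in 5 and higher dimensions}, Math. Res. Lett. 11 (2004).

\bibitem[Zha26]{Zha} T. Zhang, \emph{Both directions of Fuglede's conjecture fail in dimension two}, arXiv:2607.15632.

\end{thebibliography}

\end{document}
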